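\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{{\mathbb R}}
\def\Rd{{\R^d}}
\def\dd{\,\mathrm d}

\title[Optimal second-order Sobolev embeddings]{A P\'olya-Szeg\H{o} principle for the Hessian and optimal second-order Sobolev embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A P\'olya-Szeg\H{o} principle for the full Hessian is established. It is used to show that, for $2<p<d/2$, the best constant in the second-order Sobolev inequality is attained by a radial function. For every $1<p<d/2$, the norm of the optimal second-order Sobolev-Lorentz embedding is computed explicitly, and it is shown to equal the measure of non-compactness and every strict $s$-number. The symmetrization is carried out along the non-coincidence sets of an obstacle problem instead of along level sets. The same device gives a sharp reverse Calder\'on-Zygmund inequality.
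\end{abstract}

\maketitle

\section{Introduction}

Few features of a Sobolev embedding carry as much information as its exact norm. For first-order embeddings, the norm is within reach because of the P\'olya-Szeg\H{o} principle, which reduces the problem to radial functions. This is how Aubin and Talenti \cite{Au,T1} found the best constant in the Sobolev inequality, and how Alvino \cite{Al} found it for the optimal, Lorentz, target. Gurka, Lang, and Mihula \cite{GLM} carried Alvino's theorem over to convex cones with homogeneous weights, and deduced the exact values of the measure of non-compactness and of the Bernstein numbers. Even the symmetry problem for the first-order Caffarelli-Kohn-Nirenberg inequalities has now been settled \cite{FLZ}.

Much less is known one order higher. There are results identifying the measure of non-compactness or the Bernstein numbers with the norm, and results on the decay of the Bernstein numbers (see \cite{CLY,LM,LMOP}), but they do not tell us what the norm is. The obstruction is that the symmetric rearrangement of a smooth function need not have second-order weak derivatives (see \cite{C1}). Second-order inequalities have therefore been treated mainly:
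\begin{enumerate}[(a)]
\item for $p=2$, when the Hessian and the Laplacian have the same norm (see \cite{Li});
\item with the Laplacian in place of the Hessian, so that Talenti's comparison theorem applies (see \cite{PL,T2});
\item up to multiplicative constants (see \cite{C2}), or in limiting cases with exponential or $L^\infty$ targets (see \cite{SS}).
\end{enumerate}

In this paper, we work with the Euclidean norm $|\nabla^2u|$ of the full Hessian and with exponents $p\neq2$. Let $1<p<d/2$ and $P=dp/(d-2p)$. We associate with every $u\in C_c^\infty(\Rd)$ a radially nonincreasing function $v$ such that
\begin{equation}\label{intro:PS}
\int_0^tu^*\le\int_0^tv^*\quad\text{and}\quad\int_{B_r}|\nabla^2v|^2\le\int_0^{|B_r|}\big((\nabla^2u)^*\big)^2\qquad\text{for all $t,r>0$}.
\end{equation}
From this substitute for the P\'olya-Szeg\H{o} principle we derive our main result: \emph{for $2<p<d/2$, the best constant in}
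\begin{equation}\label{intro:Sob}
\|u\|_{P}\le S_{d,p}\|\nabla^2u\|_p
\end{equation}
\emph{is attained by a radial function}. This is the second-order counterpart of the reduction on which the Aubin-Talenti theorem rests. For the optimal target $L^{P,p}$ we find the best constant in closed form, in the whole range $1<p<d/2$:
\begin{equation}\label{intro:Lor}
\|u\|_{P,p}\le C_{d,p}\|\nabla^2u\|_p,\qquad C_{d,p}=\frac{p^2\,|B_1|^{-2/d}}{(d-2p)\sqrt{d\,(d+p(p-2))}}.
\end{equation}
To the best of our knowledge, neither statement was known for any $p\ne2$ in these ranges. Neither can be read off from (b) and the pointwise bound $|\Delta u|\le\sqrt d\,|\nabla^2u|$, which loses a constant.

Several ideas are borrowed. The obstacle problem that we use is the partial balayage of potential theory (see \cite{GS}), and writing a potential as an integral of torsion functions is familiar from Hele-Shaw flows. The idea of using an obstacle problem in place of the Calder\'on-Zygmund decomposition is due to Ouyang, Spector, and Stockdale \cite{OSS}, who applied it to a weak-type estimate for the Riesz transform. The pointwise functions in Proposition~\ref{prop:CZ} are Burkholder's (see \cite{BM,Bu}). The use of a Minkowski inequality on level sets goes back to Trudinger \cite{Tr}. In the plane, Proposition~\ref{prop:CZ} gives the bound for the Beurling transform conjectured by Iwaniec \cite{Iw}. We record this in Remark~\ref{rem:B} without any claim of priority, since it may have been observed elsewhere.

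Some questions remain open. We do not prove radial symmetry in \eqref{intro:Sob} for $p<2$, nor uniqueness of the extremal function. We also do not treat weights or derivatives of order three and higher.

Section~\ref{sec:prel} fixes the notation and lists the results that we quote. In Section~\ref{sec:PS}, we prove \eqref{intro:PS} (Theorem~\ref{thm:PS}). Section~\ref{sec:Lor} is devoted to \eqref{intro:Lor} (Theorem~\ref{thm:Lor}), and Section~\ref{sec:rad} to \eqref{intro:Sob} (Theorem~\ref{thm:rad}). Lastly, in Section~\ref{sec:s}, we show that the measure of non-compactness and all strict $s$-numbers of the optimal embedding equal $C_{d,p}$ (Theorem~\ref{thm:s}).

\section{Preliminaries}\label{sec:prel}

Unless stated otherwise, $d\ge3$, $1<p<d/2$, and
\[
n=d-1,\qquad P=\frac{dp}{d-2p},\qquad\gamma=\frac dp-2=\frac dP,\qquad\omega_d=|B_1|,
\]
where $B_r$ is the ball of radius $r$ centered at the origin. In this notation,
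\begin{equation}\label{Cdp}
C_{d,p}^{-1}=\omega_d^{2/d}\,\gamma\sqrt{(\gamma+1)^2+n}.
\end{equation}

\subsection*{Rearrangements and Lorentz spaces}
We write $f^*$ for the nonincreasing rearrangement of $|f|$, and $f^{**}(t)=\frac1t\int_0^tf^*$. For $1\le q\le s<\infty$, the Lorentz norm is given by
\[
\|f\|_{s,q}^q=\int_0^\infty t^{\frac qs-1}f^*(t)^q\dd t=s\int_0^\infty\theta^{q-1}|\{|f|>\theta\}|^{\frac qs}\dd\theta,
\]
and $\|f\|_{s,s}=\|f\|_s$. We use the following facts from \cite[Chapters~2--4]{BS}: the Hardy-Littlewood inequality, Hardy's lemma, Hardy's inequalities, the subadditivity of $f\mapsto f^{**}$, and the implication $f^{**}\le g^{**}\Rightarrow\|f\|_{s,q}\le\|g\|_{s,q}$.

\subsection*{Sobolev spaces}
We set $|\nabla^2u|^2=\sum_{i,j}|\partial_i\partial_ju|^2$. For an open set $U\subseteq\Rd$, the space $V_0^2L^p(U)$ is the completion of $C_c^\infty(U)$ in the norm $\|\nabla^2u\|_p$. We write $H^k=W^{k,2}(\Rd)$. For a function $G$ on $(0,\infty)$, let
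\[
v_G(r)=\int_r^\infty G,\qquad M_G=\big(G'^2+nG^2/r^2\big)^{1/2}.
\]
The radial function $v=v_G(|x|)$ then satisfies $|\nabla^2v|=M_G$ and $-\Delta v=G'+nG/r$.

\subsection*{Three sharp inequalities}
Alvino's inequality \cite{Al} states that, for $1\le q\le s<d$ and compactly supported Lipschitz functions $u$,
\begin{equation}\label{Alvino}
\|u\|_{\frac{ds}{d-s},q}\le\frac{s}{d-s}\,\omega_d^{-1/d}\|\nabla u\|_{s,q}.
\end{equation}

Let $\tau_m(x)=\frac1{2d}\big((m/\omega_d)^{2/d}-|x|^2\big)_+$ be the torsion function of the ball of volume $m$. Suppose that $0\le W\in H^2$, $|\{W>0\}|\le m$, and $-\Delta W\le\delta$ a.e.\ in $\{W>0\}$. Talenti's estimate \cite{T2} says that
\begin{equation}\label{Talenti}
W^*\le\delta\,\tau_m^*.
\end{equation}
Its proof uses the equation only through the bound $-\frac{\mathrm d}{\mathrm d\theta}\int_{\{W>\theta\}}|\nabla W|^2\le\delta|\{W>\theta\}|$, which follows here by testing with truncations of $W$.

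Finally, let $U\subseteq\Rd$ be a bounded open set with smooth boundary, and let $H$ be the sum of the principal curvatures of $\partial U$. The volumetric Minkowski inequality \cite{AFM} reads
\begin{equation}\label{Mink}
\int_{\partial U}|H|\dd\mathcal H^{d-1}\ge dn\,\omega_d^{2/d}|U|^{1-2/d}.
\end{equation}
For disconnected $U$, one adds up the inequalities for the components.

\subsection*{Measure of non-compactness and $s$-numbers}
The ball measure of non-compactness $\beta(T)$ of an operator $T$ is the infimum of those $r$ for which the image of the unit ball is covered by finitely many balls of radius $r$. Of the axioms of a strict $s$-number (see \cite[Section~2]{GLM}) we need only three:
\[
s_k(T)\le\|T\|,\qquad s_k(BTA)\le\|B\|s_k(T)\|A\|,\qquad s_k(\mathrm{Id}_X)=1\ \text{ if }\dim X=\infty.
\]
The quantity $\beta$ has these three properties as well. An operator is strictly singular if it is not bounded from below on any infinite-dimensional subspace.

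\section{Second-order P\'olya-Szeg\H{o} principle}\label{sec:PS}

We begin with the obstacle problem that will take the place of truncation by level sets.

\begin{prop}\label{prop:obs}
Let $d\ge2$, $N\in\mathbb N$, $f\in(L^1\cap L^2)(\Rd;\R^N)$, and $\lambda>0$. The functional
\[
J(\psi)=\int_\Rd\Big(\frac12|\nabla\psi|^2+\lambda|\psi|-f\cdot\psi\Big)
\]
has a unique minimizer $\phi=\phi[f,\lambda]$ in $H^1\cap L^1$. Set $\Omega=\{\phi\ne0\}$ and $\mu=f+\Delta\phi$.
\begin{enumerate}[(i)]
\item We have $\phi\in H^2$ and $|\mu|\le\lambda$. Moreover, $\mu=\lambda\phi/|\phi|$ a.e.\ in $\Omega$, whereas $\nabla^2\phi=0$ and $\mu=f$ a.e.\ outside $\Omega$.
\item We have $\lambda|\Omega|\le\int_\Omega|f|$.
\item If $N=1$ and $f\ge0$, then $\phi\ge0$ and equality holds in (ii). Furthermore, $|\phi[\tilde f,\tilde\lambda]|\le\phi$ whenever $|\tilde f|\le f$ and $\tilde\lambda\ge\lambda$.
\end{enumerate}
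\end{prop}
\begin{proof}
By Nash's inequality, $\|\psi\|_2\le\varepsilon\|\psi\|_1+C_\varepsilon\|\nabla\psi\|_2$ for every $\varepsilon>0$. Hence $J$ is coercive. It is also strictly convex, and the direct method gives a unique minimizer. Comparing $\phi$ with $\phi+t\psi$ and with $(1+t)\phi$, we get
\[
\int(f\cdot\psi-\nabla\phi:\nabla\psi)\le\lambda\|\psi\|_1\quad\text{for all }\psi\in H^1\cap L^1,
\]
with equality for $\psi=\phi$. Thus the left-hand side equals $\int\mu\cdot\psi$, where $|\mu|\le\lambda$ and $\mu\cdot\phi=\lambda|\phi|$ a.e. This identifies $\mu$ in $\Omega$.

The function $\psi=\phi/\sqrt{|\phi|^2+\delta^2}$ satisfies $\nabla\phi:\nabla\psi\ge0$. Therefore $\lambda\int_\Omega|\psi|\le\int_\Omega|f|$, and (ii) follows as $\delta\to0$.

Since $\Delta\phi\in L^2_{\rm loc}$, we have $\phi\in H^2_{\rm loc}$. The gradient of a Sobolev function vanishes a.e.\ on its zero set. Using this twice, we see that $\nabla^2\phi=0$, and so $\mu=f$, a.e.\ outside $\Omega$. As $|\Omega|<\infty$, it follows that $\Delta\phi\in L^1\cap L^2$, whence $\phi\in H^2$.

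In the situation of (iii), $J(|\phi|)\le J(\phi)$, so $\phi\ge0$. Since $\phi,\Delta\phi\in L^1$, we have $\int\Delta\phi=0$, which is equality in (ii). Let $\tilde\phi=\phi[\tilde f,\tilde\lambda]$. On $\{\tilde\phi>\phi\}$ we have $\tilde\mu=\tilde\lambda\ge\mu$, and so $-\Delta(\tilde\phi-\phi)\le0$ there. Testing with $(\tilde\phi-\phi)_+$ gives $\tilde\phi\le\phi$. The same argument applies to $-\tilde\phi=\phi[-\tilde f,\tilde\lambda]$.
\end{proof}

\begin{thm}\label{thm:PS}
For every $u\in C_c^\infty(\Rd)$ there is a nonnegative Lipschitz function $G$ on $(0,\infty)$ such that $v=v_G(|x|)$ satisfies
\begin{align}
u^{**}(t)&\le v^{**}(t),\label{PS1}\\
\int_{B_r}|\nabla^2v|^2&\le\int_0^{|B_r|}(\nabla^2u)^*(s)^2\dd s,\label{PS2}\\
G(r)&\le\frac rd\,(\Delta u)^{**}(|B_r|)\label{PS3}
\end{align}
for all $t,r>0$.
\end{thm}
\begin{proof}
Let $u\not\equiv0$. Set $f=|\Delta u|$, $\phi_\lambda=\phi[f,\lambda]$, $\Omega_\lambda=\{\phi_\lambda>0\}$, and $m(\lambda)=|\Omega_\lambda|$. By Proposition~\ref{prop:obs}, the functions $\phi_\lambda$ and the sets $\Omega_\lambda$ decrease as $\lambda$ increases, and
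\begin{equation}\label{doob}
\int_{\Omega_\lambda}f=\lambda m(\lambda),\qquad f\le\lambda\ \text{ a.e.\ outside }\Omega_\lambda.
\end{equation}
In particular, $m(\lambda)=0$ for $\lambda>\|f\|_\infty$, and $m(\lambda)\to\infty$ as $\lambda\to0$. Let
\[
\Lambda(t)=\sup\{\lambda:m(\lambda)>t\}.
\]
The Lebesgue measure has no atoms, so the chain $\{\Omega_\lambda\}$ can be completed to an increasing family $\{E_t\}_{t>0}$ with $|E_t|=t$. Up to null sets, $\Omega_\lambda\subseteq E_t\subseteq\Omega_{\lambda'}$ whenever $\lambda'<\Lambda(t)<\lambda$. For such $\lambda$ and $\lambda'$, \eqref{doob} yields
\[
\lambda t-(\lambda-\lambda')m(\lambda')\le\int_{E_t}f\le\lambda t.
\]
Letting $\lambda,\lambda'\to\Lambda(t)$, we obtain $F(t):=\int_{E_t}f=t\Lambda(t)$. The function $F$ is Lipschitz. By the Cauchy-Schwarz inequality, $F'(t)^2\le\frac{\mathrm d}{\mathrm dt}\int_{E_t}f^2$ a.e., and so
\begin{equation}\label{jensen}
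\int_0^tF'^2\le\int_{E_t}f^2.
\end{equation}

We define
\[
G(r)=\frac rd\,\Lambda(|B_r|).
\]
Then \eqref{PS3} holds, and $G(r)=O(r^{1-d})$ at infinity. With $t=|B_r|$, we have $-\Delta v=F'(t)$ and $G'=F'(t)-\frac nd\Lambda(t)$, so $G$ is Lipschitz. Since $|\nabla^2v|^2-(\Delta v)^2=-nr^{-n}(r^{n-1}G^2)'$,
\begin{equation}\label{radid}
\int_{B_r}|\nabla^2v|^2=\int_0^tF'^2-\frac nd\,t\Lambda(t)^2.
\end{equation}

Next, we prove \eqref{PS2}. Set $\tilde\phi_\lambda=\phi[-\Delta u,\lambda]$ and $z_\lambda=u-\tilde\phi_\lambda$. Then $|\Delta z_\lambda|\le\lambda$ and $|\tilde\phi_\lambda|\le\phi_\lambda$. Hence, for $\lambda>\Lambda(t)$, we have $\nabla^2z_\lambda=\nabla^2u$ a.e.\ outside $E_t$. The expression $Q(z)=|\nabla^2z|^2-(\Delta z)^2$ has zero integral over $\Rd$ for every $z\in H^2$, and $Q(z)\ge-\frac nd(\Delta z)^2$ pointwise. Consequently,
\[
\int_{E_t}Q(u)=\int_{E_t}Q(z_\lambda)\ge-\frac nd\lambda^2t.
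\]
Letting $\lambda\to\Lambda(t)$ and using \eqref{jensen} and \eqref{radid}, we get $\int_{B_r}|\nabla^2v|^2\le\int_{E_t}|\nabla^2u|^2$. This implies \eqref{PS2}.

It remains to prove \eqref{PS1}. By Fubini's theorem, $v=\int_0^\infty\tau_{m(\lambda)}\dd\lambda$. All the functions $\tau_m$ are radially nonincreasing, so $v^{**}=\int_0^\infty\tau_{m(\lambda)}^{**}\dd\lambda$.

Let $\lambda'<\lambda$. The function $W=\phi_{\lambda'}-\phi_\lambda$ is nonnegative and vanishes outside $\Omega_{\lambda'}$. By Proposition~\ref{prop:obs}(i), $-\Delta W\le\lambda-\lambda'$ in $\Omega_{\lambda'}$. Hence \eqref{Talenti} gives $W^{**}\le(\lambda-\lambda')\tau_{m(\lambda')}^{**}$. We add these inequalities along a partition of $[\varepsilon,2\|f\|_\infty]$ and refine the partition. The outcome is
\[
\tilde\phi_\varepsilon^{**}\le\phi_\varepsilon^{**}\le v^{**}\quad\text{for every small }\varepsilon>0.
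\]
Finally, comparing $\tilde\phi_\varepsilon$ with $u$ in the functional that it minimizes, we find $\frac12\|\nabla z_\varepsilon\|_2^2\le\varepsilon\|u\|_1$. Thus $\tilde\phi_\varepsilon\to u$ in $L^{2d/(d-2)}$, and \eqref{PS1} follows.
\end{proof}

\section{Optimal Sobolev-Lorentz embedding}\label{sec:Lor}

For $p>2$ we need a sharp estimate of the Laplacian in terms of the Hessian. It comes from the same obstacle problem.

\begin{prop}\label{prop:CZ}
Let $d\ge2$, $2<p<\infty$, and $1-\frac1{2p}\le c\le1$. Let $T$ be a homogeneous second-order differential operator with constant coefficients such that $\|Tz\|_2=\|\Delta z\|_2$ for all $z\in H^2(\Rd;\R^N)$. Then, for every $u\in C_c^\infty(\Rd;\R^N)$,
\[
\Big(1-c+\frac c{(p-1)^2}\Big)^{1/2}\|\Delta u\|_p\le\Big\|\big((1-c)|\Delta u|^2+c|Tu|^2\big)^{1/2}\Big\|_p.
\]
In particular,
\begin{equation}\label{CZ}
\|\Delta u\|_p\le\frac{p-1}{\sqrt{1+p(p-2)/d}}\,\|\nabla^2u\|_p\qquad\text{if }2<p\le d/2.
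\end{equation}
\end{prop}
\begin{proof}
Write $X=|\Delta u|$, $Y=|Tu|$, and $Z=X+Y$. Given $\lambda>0$, let $\phi=\phi[-\Delta u,\lambda]$, $\Omega=\{\phi\neq0\}$, and $z=u-\phi$. The second derivatives of $z$ and $u$ agree a.e.\ outside $\Omega$, and $|\Delta z|=\lambda$ in $\Omega$. Using the assumption on $T$ for both $u$ and $z$, and then Proposition~\ref{prop:obs}(ii), we get
\[
\int_\Omega(Y^2-X^2)=\int_\Omega(|Tz|^2-|\Delta z|^2)\ge-\lambda^2|\Omega|\ge\int_\Omega(\lambda^2-2\lambda X).
\]
In other words, $Y^2-(\lambda-X)^2$ has a nonnegative integral over $\Omega$. Both $\Omega$ and $\{Z>\lambda\}$ contain $\{X>\lambda\}$, up to a null set. On $\{X\le\lambda\}$, the integrand is positive exactly where $Z>\lambda$. Hence
\[
\int_{\{Z>\lambda\}}\big(Y^2-(\lambda-X)^2\big)\ge0.
\]
We multiply this by $\lambda^{p-3}$ and integrate over $\lambda>0$. Since
\[
\int_0^Z\big(Y^2-(\lambda-X)^2\big)\lambda^{p-3}\dd\lambda=\frac{2Z^{p-1}\big((p-1)Y-X\big)}{p(p-1)(p-2)},
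\]
we arrive at
\begin{equation}\label{burk}
\int_\Rd Z^{p-1}\big((p-1)Y-X\big)\ge0.
\end{equation}

Now let $h(\xi)=((1-c)\xi^2+c(1-\xi)^2)^{1/2}$ and $\xi_0=1-1/p$. For numbers $X,Y\ge0$, consider
\[
\Theta(X,Y)=\big((1-c)X^2+cY^2\big)^{p/2}-\frac{c\,h(\xi_0)^{p-2}}{p-1}\,Z^{p-1}\big((p-1)Y-X\big).
\]
Then
\[
\partial_Y\Theta=pcYZ^{p-2}\big(h(X/Z)^{p-2}-h(\xi_0)^{p-2}\big).
\]
We have $h(\xi)^2=(\xi-c)^2+c(1-c)$ and $0\le1-c\le c-\xi_0$. So $h\ge h(\xi_0)$ on $[0,\xi_0]$, and $h\le h(\xi_0)$ on $[\xi_0,1]$. It follows that $\Theta(X,\cdot)$ is minimal at $Y=X/(p-1)$, that is,
\[
\Theta(X,Y)\ge\big(1-c+c(p-1)^{-2}\big)^{p/2}X^p.
\]
Integrating this and using \eqref{burk}, we obtain the first assertion. For \eqref{CZ}, take $Tu=\sqrt{d/n}\,(\nabla^2u-\frac1d\Delta u\,\mathrm{Id})$ and $c=n/d$.
\end{proof}

\begin{rem}\label{rem:B}
Take $d=N=2$, $c=1$, and $T=4\bar\partial^2$. The Beurling transform $\mathcal B$ maps $4\bar\partial^2u$ to $\Delta u$, and the functions $\bar\partial^2u$ with $u\in C_c^\infty$ are dense in $L^p(\mathbb C)$. Hence $\|\mathcal B\|_{L^p\to L^p}\le p-1$ for $p>2$, as conjectured in \cite{Iw}. This remark is not used below.
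\end{rem}

\begin{thm}\label{thm:Lor}
Let $1<p<d/2$. Then
\[
\|u\|_{P,p}\le C_{d,p}\|\nabla^2u\|_p\quad\text{for every }u\in C_c^\infty(\Rd),
\]
and the constant $C_{d,p}$ from \eqref{intro:Lor} is the smallest possible.
\end{thm}
\begin{proof}
First, let $p>2$, and take $v$ from Theorem~\ref{thm:PS}. By \eqref{PS3},
\[
v^*(t)\le d^{-2}\omega_d^{-2/d}\int_t^\infty s^{\frac2d-1}(\Delta u)^{**}(s)\dd s.
\]
Hence \eqref{PS1} and Hardy's inequalities give
\[
\|u\|_{P,p}\le\|v\|_{P,p}\le\frac{P}{d^2\omega_d^{2/d}}\|(\Delta u)^{**}\|_p\le\frac{P}{d^2\omega_d^{2/d}}\cdot\frac p{p-1}\|\Delta u\|_p.
\]
Combining this with \eqref{CZ} produces exactly the constant $C_{d,p}$.

Second, let $p\le2$ and $u\not\equiv0$. Set $D=|\nabla u|$. Where $D>0$, let $H$ be the sum of the principal curvatures of the level set of $u$, and put $H=0$ elsewhere. In an orthonormal frame whose first vector is $\nabla u/D$, the first row of $\nabla^2u$ is $\nabla D$, and the complementary $n\times n$ block has trace $\pm DH$. Therefore $|\nabla^2u|^2\ge|\nabla D|^2+(DH)^2/n$ a.e. The reverse Minkowski inequality in $L^{p/2}$ then gives
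\begin{equation}\label{split}
\|\nabla^2u\|_p^2\ge\|\nabla D\|_p^2+\tfrac1n\|DH\|_p^2.
\end{equation}
Applying \eqref{Alvino} with $q=p$, first to $D$ and then to $u$, we get
\begin{equation}\label{part1}
\|\nabla D\|_p\ge\gamma(\gamma+1)\,\omega_d^{2/d}\|u\|_{P,p}.
\end{equation}

To estimate the second term, let $m(\theta)=|\{|u|>\theta\}|$. By Sard's theorem, \eqref{Mink} applies to $\{|u|>\theta\}$ for a.e.\ $\theta\in(0,\|u\|_\infty)$. By the coarea formula, $\int_{\{|u|=\theta\}}D^{-1}\le-m'(\theta)$ for a.e.\ $\theta$. So H\"older's inequality yields
\[
dn\,\omega_d^{2/d}\,m^{1-2/d}\le\Big(\int_{\{|u|=\theta\}}|H|^pD^{p-1}\Big)^{1/p}(-m')^{1-1/p}.
\]
We multiply this by $\theta^{p-1}m^{-2(p-1)/d}$, integrate, and use H\"older's inequality and the coarea formula once more. Since $p/P=1-2p/d$,
\[
\int\theta^{p-1}m^{1-2p/d}\dd\theta=\frac1P\|u\|_{P,p}^p\quad\text{and}\quad\int\theta^pm^{-2p/d}(-m')\dd\theta\le\|u\|_{P,p}^p.
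\]
We thus obtain
\begin{equation}\label{part2}
\|DH\|_p\ge n\gamma\,\omega_d^{2/d}\|u\|_{P,p}.
\end{equation}
In view of \eqref{Cdp}, the desired inequality follows from \eqref{split}--\eqref{part2}.

Finally, we prove optimality. Let $\rho(x)=(\omega_d|x|^d)^{-2p/d}$. By the Hardy-Littlewood inequality,
\begin{equation}\label{HL}
\|f\|_{L^p(\rho)}:=\Big(\int|f|^p\rho\Big)^{1/p}\le\|f\|_{P,p}.
\end{equation}
Fix $0\not\equiv\psi\in C_c^\infty(\R)$, and set $u_\varepsilon=|x|^{-\gamma}\psi(\varepsilon\log|x|)$. On the support of $u_\varepsilon$,
\[
|\nabla^2u_\varepsilon|=|x|^{-d/p}\Big(\gamma\sqrt{(\gamma+1)^2+n}\,|\psi(\varepsilon\log|x|)|+O(\varepsilon)\Big).
\]
Integration in polar coordinates shows that
\begin{equation}\label{test}
\lim_{\varepsilon\to0^+}\frac{\|u_\varepsilon\|_{L^p(\rho)}}{\|\nabla^2u_\varepsilon\|_p}=C_{d,p}.
\end{equation}
Together with \eqref{HL}, this finishes the proof.
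\end{proof}

\begin{rem}
The constant in \eqref{CZ} is optimal for $2<p<d/2$. Otherwise, the first part of the proof would give a constant smaller than $C_{d,p}$.
\end{rem}

\section{Radial extremals in the Sobolev inequality}\label{sec:rad}

Throughout this section, $2<p<d/2$, and $\dd\nu=r^n\dd r$ on $(0,\infty)$. Inequality \eqref{PS2} controls $\|\nabla^2v\|_p$ when $|\nabla^2v|$ is radially nonincreasing, but in general it controls only a weaker norm. We will maximize with respect to that weaker norm, and then show that the maximizer does have a nonincreasing $M_G$.

The weaker norm is defined by
\[
\mathcal N(F)^2=\sup\Big\{\int F^2w\dd\nu:\ w\ge0\text{ is nonincreasing},\ \int w^{\frac p{p-2}}\dd\nu\le1\Big\}.
\]
It is a lattice norm with the Fatou property, and $\mathcal N(F)\le\|F\|_{L^p(\nu)}$. Optimizing over multiples of $w$, we see that
\begin{equation}\label{Ndual}
\mathcal N(F)^p=\sup_w\int\Big(\frac p2F^2w-\frac{p-2}2w^{\frac p{p-2}}\Big)\dd\nu,
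\end{equation}
where $w$ runs over all nonnegative nonincreasing functions in $L^{p/(p-2)}(\nu)$. Taking the maximum of two such functions, we obtain
\begin{equation}\label{super}
\mathcal N(F_1)^p+\mathcal N(F_2)^p\le\mathcal N(F_1+F_2)^p\quad\text{if }F_1F_2=0.
\end{equation}

We also need the level function (see \cite{Si}). Let $\mathcal N(F)<\infty$. Regard $\Phi=\int_0^rF^2\dd\nu$ as a function of $t=r^d/d$, let $\Psi$ be its least concave majorant, and set $g=(\mathrm d\Psi/\mathrm dt)^{1/2}$. Then $g$ is nonincreasing, and it is constant on each component of the open set $\{\Psi>\Phi\}$. Moreover, $\mathcal N(F)=\|g\|_{L^p(\nu)}$, and the supremum in \eqref{Ndual} is attained at $w=g^{p-2}$.

\begin{prop}\label{prop:ex}
Let $K$ be the supremum of $\|v_G\|_{L^P(\nu)}/\mathcal N(M_G)$ over all locally absolutely continuous $G$ with $0<\mathcal N(M_G)<\infty$. Then $K$ is finite and is attained at some $G\ge0$.
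\end{prop}
\begin{proof}
The one-dimensional Sobolev inequality on $(r,2r)$ gives
\[
G(r)^2\le Cr^{2-d}\int_0^{2r}M_G^2\dd\nu.
\]
We use this in two ways. Taking for $w$ a multiple of $\chi_{(0,2r)}$, we get a pointwise bound. Alternatively, we multiply by $r^{-2}\psi(r)$, where $0\le\psi\in L^{p/(p-2)}(\nu)$, integrate, and take for $w$ a multiple of $\int_{r/2}^\infty\psi(s)\frac{\mathrm ds}s$. Together with Hardy's inequalities, this yields
\begin{equation}\label{apriori}
\sup r^{\gamma+1}|G|+\sup r^\gamma|v_G|+\|G/r\|_{L^p(\nu)}+\|v_G/r^2\|_{L^p(\nu)}\le C\mathcal N(M_G).
\end{equation}
Since $\|v\|_{L^P(\nu)}^P\le(\sup r^\gamma|v|)^{P-p}\|v/r^2\|_{L^p(\nu)}^p$, we have $K<\infty$.

Let $G_i$ be a maximizing sequence with $\mathcal N(M_{G_i})=1$, and write $v_i=v_{G_i}$. Passing to $|G_i|$, we may assume that $G_i\ge0$. The problem is invariant under $G\mapsto R^{\gamma+1}G(R\,\cdot)$, so by the last inequality we may also assume that $\inf_iv_i(1)>0$. Along a subsequence, $G_i\to G$ locally uniformly and weakly in $H^1_{\rm loc}(0,\infty)$. By \eqref{apriori}, $v_i\to v=v_G\not\equiv0$ pointwise. By lower semicontinuity, $\theta:=\mathcal N(M_G)\in(0,1]$.

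Given $\varepsilon\in(0,\theta)$, choose a compact interval $L\subseteq(0,\infty)$ such that $\mathcal N(\chi_LM_G)>\theta-\varepsilon$ and $\|v_{G-\chi_LG}\|_{L^P(\nu)}<\varepsilon$. Let $0\le\kappa\le1$ be a smooth function that vanishes on $L$, equals $1$ near $0$ and $\infty$, and satisfies $|r\kappa'|\le\varepsilon$. Then $M_{\kappa G_i}\le\kappa M_{G_i}+\varepsilon G_i/r$. By \eqref{super}, \eqref{apriori}, and lower semicontinuity,
\[
\limsup\mathcal N(M_{\kappa G_i})\le\big(1-(\theta-\varepsilon)^p\big)^{1/p}+C\varepsilon.
\]
Now $v_i-v=v_{\kappa G_i}-v_{\kappa G}+v_{(1-\kappa)(G_i-G)}$, and the last term tends to $0$ in $L^P(\nu)$. Letting $\varepsilon\to0$, we get $\limsup\|v_i-v\|_{L^P(\nu)}\le K(1-\theta^p)^{1/p}$. The Brezis-Lieb lemma \cite{BL} then gives
\[
K^P\le\|v\|_{L^P(\nu)}^P+K^P(1-\theta^p)^{P/p}\le K^P\big(\theta^P+(1-\theta^p)^{P/p}\big).
\]
Since $P>p$, this forces $\theta=1$ and $\|v\|_{L^P(\nu)}=K$.
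\end{proof}

\begin{prop}\label{prop:mono}
If $G\ge0$ is a maximizer from Proposition~\ref{prop:ex}, then $G>0$ and $M_G$ is nonincreasing.
\end{prop}
\begin{proof}
Write $v=v_G$ and $M=M_G$, and normalize $G$ so that $\mathcal N(M)^p=\int v^P\dd\nu$. Let $\Phi,\Psi,g$ be associated with $M$ as above. Set
\[
w=g^{p-2},\qquad a=-G',\qquad b=G/r,\qquad I(r)=\int_0^rv^{P-1}\dd\nu>0.
\]
Thus $M^2=a^2+nb^2$. A dot denotes $r\frac{\mathrm d}{\mathrm dr}$.

\emph{Step 1: The Euler-Lagrange equation.} Let $\psi\in C_c^\infty(0,\infty)$, and let $w_\varepsilon$ be the optimal function in \eqref{Ndual} for $M_\varepsilon=M_{G+\varepsilon\psi}$. Then
\[
K^{-p}\|v+\varepsilon v_\psi\|_{L^P(\nu)}^p-K^{-p}\|v\|_{L^P(\nu)}^p\le\mathcal N(M_\varepsilon)^p-\mathcal N(M)^p\le\frac p2\int w_\varepsilon(M_\varepsilon^2-M^2)\dd\nu.
\]
The concave majorants converge uniformly as $\varepsilon\to0$, so $w_\varepsilon\to w$ a.e.\ and locally boundedly. Dividing by $\varepsilon$ and using both signs of $\psi$, we get $\int\psi I\dd r=\int w(G'\psi'+nG\psi/r^2)\dd\nu$. Hence
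\begin{equation}\label{EL}
(wa)^{\cdot}=r^{2-d}I-nw(a+b),\qquad\dot b=-(a+b).
\end{equation}
In particular, $wa$ is locally Lipschitz. Since $I>0$, the function $w$ cannot vanish on an interval, so $w>0$. As $g\in L^p(\nu)$, all components of $\{\Psi>\Phi\}$ are therefore bounded. We call them \emph{gaps}.

Suppose that $w$ jumps at $r$. Then $\Psi-\Phi\ge0$ vanishes at $r$, whence $M(r-)\ge g(r-)>g(r+)\ge M(r+)$. But $M^2=(wa)^2/w^2+nb^2$ shows that $M(r-)\le M(r+)$. So $w$ is continuous. It follows that $G$ and $wa$ are $C^1$, and that $M=g$ outside the gaps.

If $G(r)=0$, then $a(r)=0$ and $(wa)'(r)>0$, which makes $G$ negative just to the right of $r$. Hence $G>0$.

Outside the gaps, $w$ is the unique positive solution $\xi$ of $\xi^{2/(p-2)}-(wa)^2/\xi^2=nb^2$. By the implicit function theorem, this solution is a $C^1$ function of $r\in(0,\infty)$. On each gap, $w$ is constant. Therefore $w$ is locally Lipschitz.

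\emph{Step 2: Scale-invariant variables.} Define
\[
k=\frac ab,\quad j=\frac{r^{2-d}I}{wb}>0,\quad\ell=\frac{r^2b}v>0,\quad\eta=d-\frac{r^dv^{P-1}}I,\quad\varrho=-\frac{\dot w}w\ge0.
\]
Since $v$ is decreasing, $0\le\eta<d$. From \eqref{EL} we obtain, a.e.,
\begin{gather}
\dot k=j-(k+1)(n-k)+\varrho k,\qquad\dot j/j=3+k-\eta+\varrho,\label{kj}\\
\dot\ell/\ell=1-k+\ell,\qquad\dot\eta=(d-\eta)\big((P-1)\ell-\eta\big),\label{le}\\
M\dot M=b^2\big(\varrho k^2+kj-n(k+1)^2\big).\label{Mdot}
\end{gather}
In the gaps, $\varrho=0$. Almost everywhere outside them, $\varrho=-(p-2)\dot M/M$, which can be solved for $\varrho$ by means of \eqref{Mdot}. In both cases,
\begin{equation}\label{rho}
\varrho\le(p-2)\frac{\big(n(k+1)^2-kj\big)_+}{n+(p-1)k^2}.
\end{equation}

Where $k\le-1$, \eqref{rho} gives $|k|\varrho\le\frac{p-2}{p-1}(n|k+1|+j)$, and so $\dot k\ge\frac j{p-1}+(k+1)^2$. If this occurred at some point, $k$ would blow up backwards at a positive radius. Hence $k>-1$, and $b$ is decreasing. The function $\zeta=j/(k+1)$ is thus positive, and
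\begin{equation}\label{zeta}
\dot\zeta/\zeta=n+3-\eta-\zeta+\frac\varrho{k+1}.
\end{equation}

\emph{Step 3: Two upper bounds.} We claim that
\begin{equation}\label{bounds}
j\le(n-1)(n-k),\qquad\text{and}\qquad\zeta\le n+A_0\ \text{ if }n\ge6,\quad\text{where }A_0=\frac{4p+1}3.
\end{equation}
Let $h=nb-a=r^{-n}(r^nG)'$. By \eqref{EL}, $(wh)'\le-r^{-n}I$. If $h$ were negative at some point, it would stay below a negative constant from there on, contradicting $G>0$. Hence $wh\ge\int_r^\infty s^{-n}I(s)\dd s\ge r^{2-d}I/(n-1)$, which is the first bound.

For the second, note that $(4p+1)^2\le16n(p-1)$. This follows from $n\ge6$ if $p\le7/2$, and from $n\ge2p-1$ if $p\ge7/2$. Consequently, $n+\xi A_0\le\frac43(n+(p-1)\xi^2)$ for all real $\xi$. Where $A:=\zeta-n\ge A_0$, we apply this with $\xi=\max\{-k,0\}<1$ and deduce from \eqref{rho} that
\[
\frac\varrho{k+1}\le(p-2)\frac{n+\xi A}{n+(p-1)\xi^2}\le(p-2)\Big(\frac43+\frac{A-A_0}n\Big).
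\]
Since $A_0=3+\frac43(p-2)$ and $p-2<n/2$, \eqref{zeta} gives $\dot A\le-\frac12(A-A_0)^2$ there. If $A>A_0$ at some point, then $A$ would blow up backwards at a positive radius. This proves \eqref{bounds}.

\emph{Step 4: A Pohozaev identity.} Set
\[
\mathcal P=r^d\Big[\frac{wa^2}2-\frac{nwb^2}2-(\gamma+1)wab+\Big(\frac12-\frac1p\Big)g^p+\frac{v^P}P\Big]+r^2bI-\gamma vI.
\]
We differentiate $\mathcal P$ as a function of $r,wa,b,w,v,I$, using \eqref{EL}, $\dot v=-r^2b$, and $\dot I=r^dv^{P-1}$. The coefficient of $\dot w$ is $\frac12r^d(g^2-M^2)$, and $\dot w\,(g^2-M^2)=0$ a.e. The remaining terms add up to
\[
\dot{\mathcal P}=d\Big(\frac12-\frac1p\Big)r^dw(g^2-M^2).
\]
Every term of $\mathcal P$ is integrable with respect to $\mathrm dr/r$. Indeed, $\int wM^2\dd\nu=\int g^p\dd\nu<\infty$ and $\int GI\dd r=\int v^P\dd\nu$, while for $vI$ one uses H\"older's and Hardy's inequalities. So $\mathcal P\to0$ along a sequence $r\to0$. The integral of $w(g^2-M^2)$ over each gap vanishes. Therefore, for $r$ in a gap $(r_1,r_2)$,
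\begin{equation}\label{poh1}
\mathcal P(r)=d\Big(\frac12-\frac1p\Big)w\int_{r_1}^r(g^2-M^2)\dd\nu.
\end{equation}
On the other hand, in the variables of Step~2,
\begin{equation}\label{poh2}
\mathcal P=r^dwb^2j\Big(1-\frac{n-(p-1)k}{p\zeta}-\frac\eta{P\ell}\Big)+\Big(\frac12-\frac1p\Big)r^dw(g^2-M^2).
\end{equation}

\emph{Step 5: The minimum of $M$ in a gap.} Suppose that there is a gap $(r_1,r_2)$. In it, $g$ is constant, $M$ is $C^2$, and $M<g$ somewhere. We have $M=g$ at $r_2$, and also at $r_1$ if $r_1>0$. If $r_1=0$, there are two possibilities as $r\to0$. Either $b\to\infty$, and then $M\to\infty$. Or $b$ is bounded, and then $v$ is bounded, $j=O(r^2)$, and $\dot M<0$ near $0$ by \eqref{Mdot}. In every case, $M$ attains its minimum over the gap at an interior point $r_0$, and $M(r_0)<g$. In the rest of this step, all functions are evaluated at $r_0$.

By \eqref{Mdot}, $kj=n(k+1)^2$. Thus $k>0$, $j\ge4n$, and $\zeta=n+n/k$. The first bound in \eqref{bounds} gives $4n<n(n-1)$, so $n\ge6$. The second one, together with $2<p<(n+1)/2$, then gives
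\begin{equation}\label{klow}
k\ge\frac{3n}{4p+1},\qquad\text{whence}\qquad k>\frac65\quad\text{and}\quad pk\ge\frac{2n}3.
\end{equation}
At a minimum, the derivative of $kj-n(k+1)^2$ is nonnegative, that is, $\dot j/j\ge\frac{k-1}{k(k+1)}\dot k$. By \eqref{kj}, $\dot k=(k+1)(k+n/k)$, and so
\[
\eta\le4-\frac{n(k-1)}{k^2}\le4-\frac{6(k-1)}{k^2}.
\]

Since $g^2-M^2$ is maximal at $r_0$, the right-hand side of \eqref{poh1} does not exceed the last term of \eqref{poh2}. Furthermore, $n-(p-1)k\le n-pk/2\le2n/3$ by \eqref{klow}, and $p\zeta\ge2n(k+1)/k$. Hence
\[
\frac\eta{P\ell}\ge1-\frac k{3(k+1)},\qquad\text{and so}\qquad P\ell\le\frac{3(k+1)}{2k+3}\Big(4-\frac{6(k-1)}{k^2}\Big).
\]
The right-hand side is always less than $6$. It is less than $4$ when $6/5\le k\le4$, because $4k^3-18k^2+18<0$ on this interval.

By \eqref{klow},
\[
\frac1P\le\frac{3k}{2n}-\frac2{n+1}<\frac{3(k-1)}{2n}.
\]
So $P(k-1)>4$. If $k\ge4$, then also $P(k-1)>6$, since $P>2$. Altogether,
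\begin{equation}\label{trap}
\ell<k-1\qquad\text{and}\qquad\eta_*:=\max\{\eta,P\ell\}<k+3\qquad\text{at }r_0.
\end{equation}

\emph{Step 6: The contradiction.} Let $k_0,\ell_0,\zeta_0$ be the values at $r_0$. Consider any interval $[r_0,r_*]$, possibly degenerate, on which $k\ge k_0$. By \eqref{le} and \eqref{trap}, we have $\ell\le\ell_0$ on this interval, and consequently $\eta\le\eta_*$. By \eqref{zeta},
\[
\zeta\ge\min\{\zeta_0,\,n+3-\eta_*\}>n-k_0\quad\text{on }[r_0,r_*].
\]
Hence $\dot k\ge(k+1)(\zeta-n+k)>0$ a.e.\ near $r_*$, and the interval can be extended. We conclude that $k\ge k_0$ on $[r_0,\infty)$.

Since $\dot G=-kG$, it follows that $v(r_0)\le r_0G(r_0)/(k_0-1)$. This means that $\ell_0\ge k_0-1$, contrary to \eqref{trap}. So there are no gaps, and $M=g$ is nonincreasing.
\end{proof}

The main theorem now follows quickly.

\begin{thm}\label{thm:rad}
Let $2<p<d/2$. The best constant $S_{d,p}$ in the inequality
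\[
\|u\|_P\le S_{d,p}\|\nabla^2u\|_p,\quad u\in V_0^2L^p(\Rd),
\]
is attained by a positive, radial, strictly radially decreasing function $u_0$. Moreover, $|\nabla^2u_0|$ is radially nonincreasing.
\end{thm}
\begin{proof}
Let $u\in C_c^\infty(\Rd)$, and take $G$ from Theorem~\ref{thm:PS}. Set $F(r)=(\nabla^2u)^*(|B_r|)$. By \eqref{PS2} and Hardy's lemma,
\[
\mathcal N(M_G)\le\mathcal N(F)\le\|F\|_{L^p(\nu)}=(d\omega_d)^{-1/p}\|\nabla^2u\|_p.
\]
By \eqref{PS1}, $\|u\|_P\le(d\omega_d)^{1/P}\|v_G\|_{L^P(\nu)}$. Hence $S_{d,p}\le(d\omega_d)^{-2/d}K$.

Now let $G$ be the maximizer from Proposition~\ref{prop:ex}, and set $u_0=v_G(|x|)$. By Proposition~\ref{prop:mono}, $G>0$ and $\mathcal N(M_G)=\|M_G\|_{L^p(\nu)}$. By \eqref{apriori}, the functions $u_0/|x|^2$ and $|\nabla u_0|/|x|$ belong to $L^p$. Cutting off near $0$ and $\infty$ and mollifying, we see that $u_0\in V_0^2L^p(\Rd)$. Since $\|u_0\|_P=(d\omega_d)^{-2/d}K\|\nabla^2u_0\|_p$, the function $u_0$ is extremal.
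\end{proof}

\section{Exact size of the non-compactness}\label{sec:s}

With the norm of the optimal embedding known, the quantities studied in \cite{GLM} can be evaluated at second order.

\begin{thm}\label{thm:s}
Let $1<p<d/2$, let $U\subseteq\Rd$ be a nonempty open set, and let $E\colon V_0^2L^p(U)\to L^{P,p}(U)$ be the embedding operator. For every strict $s$-number $s$ and every $k\in\mathbb N$,
\[
s_k(E)=\beta(E)=\|E\|=C_{d,p}.
\]
Furthermore, $E$ is not strictly singular.
\end{thm}
\begin{proof}
Theorem~\ref{thm:Lor} gives $\|E\|\le C_{d,p}$. We may assume that $0\in U$. By \eqref{test}, there is $u\in C_c^\infty(\Rd\setminus\{0\})$ such that $\|\nabla^2u\|_p=1$ and $\lambda:=\|u\|_{L^p(\rho)}$ is as close to $C_{d,p}$ as we wish. The dilations $u_i=R_i^\gamma u(R_i\,\cdot)$ have the same two norms. If $R_i$ grows fast enough, their supports are disjoint and contained in $U$. Define
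\[
A(\alpha_i)=\sum_i\alpha_iu_i,\qquad Bf=\Big(\lambda^{-p}\int f\,|u_i|^{p-2}u_i\,\rho\Big)_i.
\]
Then $A\colon\ell_p\to V_0^2L^p(U)$ is an isometry. By H\"older's inequality and \eqref{HL}, $B\colon L^{P,p}(U)\to\ell_p$ has norm at most $1/\lambda$. Since $BEA=\mathrm{Id}_{\ell_p}$, we obtain $s_k(E)\ge\lambda$ and $\beta(E)\ge\lambda$, and $E$ is bounded from below on $A(\ell_p)$. It remains to let $\lambda\to C_{d,p}$.
\end{proof}

\end{document}
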